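\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nil}{Nil}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\id}{\mathrm{id}}
\newcommand{\p}[1]{\bigskip\noindent\textbf{#1.}}

\title{Homotopically trivial symmetries of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

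\begin{document}

\begin{abstract}
A diffeomorphism of a compact 3-manifold $M$ is homotopically trivial if it is homotopic to the identity as a map of the pair $(M,\partial M)$. We study the problem of embedding finite groups of such diffeomorphisms in connected groups, which Freedman and Yau solved for Haken manifolds. We solve it for all compact 3-manifolds, including reducible and non-orientable ones: every finite group of homotopically trivial diffeomorphisms lies in a compact connected Lie subgroup of $\Diff(M)$. In particular, a periodic diffeomorphism belongs to a circle action if and only if it is homotopically trivial. As an application, for closed $M$ the identity component of $\Homeo(M)$ contains torsion if and only if $M$ admits a nontrivial circle action.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact, connected, smooth manifold, possibly non-orientable and possibly with boundary. We call $f\in\Diff(M)$ \emph{homotopically trivial} if it is homotopic to the identity through maps of the pair $(M,\partial M)$. In a finite group $Q<\Diff(M)$, the homotopically trivial elements form a normal subgroup, which we denote by $Q_0$. The obvious source of such elements is a smooth action of a compact connected Lie group. The \emph{embedding problem} asks whether this is the only source.

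In dimension 3, the problem goes back to Tollefson \cite{tollefson70,tollefson73}. Freedman--Yau \cite{freedman-yau} solved it for orientable Haken manifolds, where the connected group is a torus. Other aspherical manifolds, and spherical ones, can be treated using the geometrization of finite group actions by Meeks--Scott \cite{meeks-scott} and Dinkelbach--Leeb \cite{dinkelbach-leeb}.

Less is known when $\pi_2(M)\neq0$. Chen--Tshishiku \cite[Thm.\ 1.5]{chen-tshishiku} showed that if a closed, oriented, reducible 3-manifold has a nontrivial orientation-preserving periodic diffeomorphism that is trivial in $\Out(\pi_1(M))$, then it is a connected sum of lens spaces. Such a manifold has circle actions, but the given diffeomorphism need not belong to any of them. Indeed, the same paper constructs involutions that are trivial in $\Out(\pi_1(M))$ and are not isotopic to the identity. To our knowledge, the embedding problem has remained open for reducible manifolds and for manifolds containing two-sided projective planes. We solve it for every compact 3-manifold, in a form that is compatible with any further finite symmetry.

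In the statement, and throughout the paper, $N$ denotes $M$ itself if $M$ is closed, and the double of $M$ otherwise. Recall that $\pi_1(N)$ has $0$, $1$, $2$, or infinitely many ends.

\begin{mainthm}
Let $M$ be a compact, connected $3$-manifold, and let $Q<\Diff(M)$ be a finite group. Then there is a compact connected Lie group $K<\Diff(M)$, acting smoothly and normalized by $Q$, such that $K\cap Q=Q_0$.

If $Q_0\neq1$, then $K$ can be taken to be a torus when $\pi_1(N)$ has one end, and a circle when $\pi_1(N)$ has infinitely many ends.
\end{mainthm}

\p{Application to homotopy and isotopy}
Friedman--Witt \cite{friedman-witt} found diffeomorphisms of reducible 3-manifolds that are homotopic, but not isotopic, to the identity. The Main Theorem shows that no such diffeomorphism has finite order.

\begin{corollary}\label{cor:periodic}
For a periodic diffeomorphism $f$ of a compact, connected $3$-manifold, the following are equivalent.
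\begin{enumerate}
\item $f$ is homotopically trivial.
\item $f$ is isotopic to the identity.
\item $f$ belongs to a smooth circle action.
\end{enumerate}
\end{corollary}

\p{Topological actions}
Corollary \ref{cor:periodic} is false for homeomorphisms. There is an orientation-preserving involution of $S^3$ whose fixed set is a wild circle \cite{montgomery-zippin}, whereas every continuous circle action on a closed 3-manifold is conjugate to a smooth one \cite{raymond}. Nevertheless, using Pardon's smoothing theorem \cite{pardon}, we can determine when the identity component $\Homeo_0(M)$ contains torsion.

\begin{theorem}\label{thm:homeo}
Let $M$ be a closed, connected $3$-manifold. The following are equivalent.
\begin{enumerate}
\item Some nontrivial periodic homeomorphism of $M$ is homotopic to the identity.
\item $\Homeo_0(M)$ is not torsion free.
\item $M$ admits a nontrivial smooth circle action.
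\end{enumerate}
\end{theorem}

The manifolds in (3) were classified by Raymond and Orlik \cite{raymond,orlik-raymond}.

\p{Related work} Two constructions from the literature mark the limits of the Main Theorem.

\begin{remark}[Sphere twists]\label{rmk:twist}
Consider the involution of $S^1\times S^2$ that acts on each sphere by a half-turn, with an axis that traverses a noncontractible loop in $\R P^2$. It represents the nontrivial sphere twist. By taking equivariant connected sums, Chen--Tshishiku \cite[\S5]{chen-tshishiku} realize every nontrivial product of sphere twists on a connected sum of lens spaces by an involution. Hence homotopical triviality cannot be weakened to triviality on homotopy groups in degrees one and two.
\end{remark}

\begin{remark}[Dimension 4]
The analogue of the Main Theorem fails for $T^2\times S^2$. For each odd prime $p$, the construction of Csik\'os--Pyber--Szab\'o \cite{CPS} embeds the Heisenberg group of order $p^3$ in
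\[C^\infty(T^2,\SO(3))\rtimes T^2<\Diff(T^2\times S^2).\]
The group on the left has four components, so every element of the Heisenberg group is isotopic to the identity. On the other hand, a compact connected Lie group acting effectively on a 4-manifold has dimension at most $10$, and there are finitely many such groups up to isomorphism. By Jordan's theorem, none of them contains the Heisenberg group when $p$ is large.
\end{remark}

\p{About the proof}
The main case is that of infinitely many ends. There the argument has two parts. We first construct a circle action on the universal cover, and then we show that it descends. The construction uses only the action on the fundamental group, and it gives the following result.

\begin{theorem}\label{thm:pi1}
Let $M$ be a closed, oriented $3$-manifold whose fundamental group has infinitely many ends. Let $f$ be an orientation-preserving periodic diffeomorphism that is trivial in $\Out(\pi_1(M))$. Then some lift of $f$ belongs to a smooth circle action on the universal cover that is normalized by the deck group. If $f$ has order at least $3$, then this action descends to $M$.
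\end{theorem}

For an involution, a deck transformation may reverse the direction of the circle. This happens in Remark \ref{rmk:twist}. We show that such a reversal is detected by the second Wu class of the mapping torus, so it cannot occur for a homotopically trivial involution.

The construction relies on an argument of Chen--Tshishiku \cite[\S\S3--4]{chen-tshishiku}, who combine the equivariant sphere theorem with a fixed-point argument of Borel \cite{borel}. We carry out their argument on the universal cover, where projective planes cause no difficulty. We use the Poincar\'e conjecture, proved by Perelman \cite{morgan-tian}, without further comment.

\p{Section outline}
In \S\ref{sec:lifting} we pass to the universal cover and prove the descent criterion. In \S\ref{sec:decompose} we cut the universal cover into round pieces. We prove the Main Theorem in \S\ref{sec:circle} for infinitely many ends, and in \S\ref{sec:geometric} for the remaining cases. The applications are deduced in \S\ref{sec:applications}.

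\section{Lifting and descending group actions}\label{sec:lifting}

In this section we restate the Main Theorem on the universal cover (\S\ref{sec:setup}). We then give a condition under which a circle action that is normalized by the deck group must commute with it (\S\ref{sec:descent}).

\subsection{Passing to the universal cover}\label{sec:setup}

Fix $M$ and $Q$ as in the Main Theorem. If $\partial M\neq\emptyset$, let $r$ be the involution of $N$ that exchanges the two copies of $M$. We form the double using a $Q$-invariant collar, so that $Q\times\langle r\rangle$ acts smoothly on $N$. If $M$ is closed, set $r=\id$.

Let $X$ be the universal cover of $N$. We consider the groups
\[\pi<\Pi<\Gamma<\Diff(X),\]
where $\pi$ is the deck group, $\Pi$ consists of all lifts of elements of $\langle r\rangle$, and $\Gamma$ consists of all lifts of elements of $Q\times\langle r\rangle$. Both $\pi$ and $\Pi$ are normal of finite index in $\Gamma$. So is the orientation-preserving subgroup $\pi^+<\pi$. The action of $\Gamma$ is proper and cocompact, and we fix a $\Gamma$-invariant Riemannian metric on $X$. Note that a diffeomorphism commuting with $\pi$ has bounded displacement.

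A \emph{wall} is a component of the preimage of $\partial M$. A \emph{chamber} is a component of the preimage of $M$, or of the preimage of $r(M)$. If $M$ is closed, then there are no walls and $X$ is the only chamber. Since $X$ is simply connected, each wall $W$ separates $X$. There is a lift $s_W$ of $r$ that fixes $W$ pointwise. It exchanges the two sides of $W$, so its fixed set is exactly $W$. When walls exist, $\Pi$ is generated by $\pi$ and any one $s_W$.

We define two more normal subgroups of $\Gamma$:
\begin{align*}
C&=\{g\in\Gamma: g\text{ preserves orientation and commutes with }\pi\},\\
G&=\{g\in C: g\text{ commutes with $\Pi$, preserves each chamber,}\\
&\hspace{5.2em}\text{and covers an element of }Q_0\}.
\end{align*}

\begin{lemma}\label{lem:lift}
Every element of $Q_0$ has a lift in $G$.
\end{lemma}

\begin{proof}
Fix $f\in Q_0$. A homotopy of pairs from $\id$ to $f$ doubles to a homotopy on $N$ that commutes with $r$ and maps each copy of $M$ into itself. Lift it to a homotopy $H_t:X\to X$ with $H_0=\id$. Then $H_1\in\Gamma$ covers $f$. By uniqueness of lifts, each $H_t$ commutes with $\Pi$. In particular the tracks of $H$ have bounded diameter, so $H$ is proper and $H_1$ preserves orientation. A track that starts in a chamber remains there, so $H_1$ preserves each chamber.
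\end{proof}

\begin{lemma}\label{lem:reduction}
Let $L<\Diff(X)$ be a connected Lie group that acts smoothly and preserves some $\pi$-invariant Riemannian metric. Assume that $L$ contains $G$, commutes with $\Pi$, and is normalized by $\Gamma$. Then a group $K$ as in the first assertion of the Main Theorem exists. It is a torus if $L$ is abelian, and a circle if $L$ is a circle.
\end{lemma}

\begin{proof}
The group $L$ acts on $N$ by isometries. Let $K$ be the closure of its image in the compact Lie group $\Isom(N)$. This is also the closure in the uniform topology, so $K$ is normalized by $Q$ and commutes with $r$. Since $K$ is connected, it preserves $M$. Since it commutes with $r$, it acts effectively on $M$. We have $Q_0<K$ by Lemma \ref{lem:lift}, and $K\cap Q<Q_0$ because $K$ is connected. The last sentence is clear, since the kernel of $L\to K$ lies in the discrete group $\pi$.
\end{proof}

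\subsection{A descent criterion}\label{sec:descent}

We write a circle action as $\rho_t$, where $t\in\R/\Z$.

\begin{proposition}\label{prop:descent}
Let $\rho$ be an effective smooth circle action on $X$ that has a fixed point and is normalized by $\Pi$. Suppose that some nontrivial element $h=\rho_\theta$ commutes with $\Pi$, preserves each chamber, and covers a diffeomorphism of $N$ that is homotopic to the identity. Then $\rho$ commutes with $\Pi$.
\end{proposition}

The second case of the proof is a homotopy-invariant version of the fact that sphere twists are detected by their action on framings; compare \cite{BBP}.

\begin{proof}
Each $\gamma\in\Pi$ either commutes with $\rho$ or \emph{reverses} it, meaning that $\gamma\rho_t\gamma^{-1}=\rho_{-t}$. Suppose that some $\gamma$ reverses $\rho$. Since $\gamma$ commutes with $h$, we have $\theta=1/2$. Since $\Pi$ is generated by $\pi$ and the reflections in walls, we can assume that $\gamma=s_W$ for a wall $W$, or that $\gamma\in\pi$.

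\p{Case: $\gamma=s_W$}
Let $\xi$ be the vector field generating $\rho$. Since $\gamma_*\xi=-\xi$, at each point of $W$ the field $\xi$ is either zero or transverse to $W$. Its zero set has codimension at least $2$, so the union of the orbits that meet $W$ contains a nonempty open set. Free orbits are dense, so some $x\in W$ has a free orbit.

We have $\gamma(\rho_tx)=\rho_{-t}x$. Hence the orbit of $x$ meets $W$ exactly at $t=0$ and $t=1/2$. The two complementary arcs are exchanged by $\gamma$, so they lie on opposite sides of $W$. They are also exchanged by $h$. This is impossible, because $h$ preserves each chamber.

\p{Case: $\gamma\in\pi$}
Let $f$ be the diffeomorphism of $N$ covered by $h$, and let $Y$ be its mapping torus. The closed 4-manifold $Y$ is homotopy equivalent to $N\times S^1$. The second Wu class $v_2=w_2+w_1^2$ vanishes for every closed 3-manifold, hence also for $N\times S^1$. Wu classes are homotopy invariants, so
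\begin{equation}\label{eqn:wu}
w_2(Y)+w_1(Y)^2=0.
\end{equation}

The bundle $E=TN\oplus\Lambda^3TN$ has a canonical orientation, which is preserved by every diffeomorphism of $N$. The mapping torus of the action of $f$ on $E$ is an oriented bundle over $Y$ with total Stiefel--Whitney class $w(Y)(1+w_1(Y))$. By (\ref{eqn:wu}) it has a spin structure. In other words, its oriented frame bundle has a double cover that is nontrivial over each fiber. Cutting $Y$ along $N$, we obtain a spin structure on $E$ to which the action of $f$ lifts.

Now pull back to $X$. Let $F$ be the oriented frame bundle of $TX\oplus\Lambda^3TX$. We obtain a double cover $\widetilde F\to F$, an action of $\pi$ on $\widetilde F$, and a lift $\widetilde h$ of $h$ that commutes with this action. Let $\epsilon$ be the covering involution of $\widetilde F\to F$.

The flow induced by $\rho$ on $F$ lifts uniquely to a flow $\widetilde\rho_t$ on $\widetilde F$, where $t\in\R$. At a fixed point, the isotropy representation of $\rho$ is faithful, so it rotates a 2-plane exactly once. This loop generates $\pi_1(\GL_4^+(\R))$. Since $F$ is connected, it follows that
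\[\widetilde\rho_1=\epsilon.\]
For the same reason, $\widetilde\rho_{1/2}$ equals $\widetilde h$ or $\epsilon\widetilde h$, so it commutes with $\gamma$. However, $\gamma\widetilde\rho_t\gamma^{-1}$ is a flow lifting $\rho_{-t}$, so it equals $\widetilde\rho_{-t}$. Thus $\widetilde\rho_{1/2}=\widetilde\rho_{-1/2}$, and $\widetilde\rho_1=\id$. This is a contradiction.
\end{proof}

\section{Decomposing the universal cover}\label{sec:decompose}

In this section we assume that $X$ has more than one end. We cut $X$ along an invariant family of spheres (\S\ref{sec:pieces}), and we show that in the cases of interest the pieces are round 3-spheres (\S\ref{sec:round}).

\subsection{Sphere systems and pieces}\label{sec:pieces}

We use the equivariant sphere theorem in the following form \cite{meeks-yau,dunwoody,jaco-rubinstein}. A finite group of diffeomorphisms of a closed orientable 3-manifold preserves a finite union of disjoint embedded spheres, such that cutting along these spheres and capping with balls yields irreducible manifolds. The group is not required to preserve orientation.

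Apply this to the action of $\Gamma/\pi^+$ on $X/\pi^+$, and lift the spheres to $X$. An orientable irreducible 3-manifold has trivial $\pi_2$, so by Mayer--Vietoris the lifts generate $H_2(X)$. Each lift separates $X$. Those with a bounded side are null-homologous, and we discard them. The result is a locally finite, $\Gamma$-invariant family $\cS$ of disjoint spheres such that
\begin{itemize}
\item the spheres of $\cS$ generate $H_2(X)$, and
\item both sides of each $S\in\cS$ are unbounded.
\end{itemize}
The family is nonempty because $H_2(X)\cong H^1_c(X)\neq0$. Its dual graph is a tree because $X$ is simply connected.

The stabilizer of $S\in\cS$ is finite, so it preserves a metric of curvature $1$ on $S$. Choose such metrics $\Gamma$-equivariantly. Choose also a locally finite family of disjoint collars $S\times[-1,1]$, on which each $\gamma\in\Gamma$ has the form $(x,t)\mapsto(\gamma x,\pm t)$.

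Let $U$ be a component of $X\setminus\bigcup\cS$, and let $U'$ be the union of $U$ with the open collars of the adjacent spheres. Given an adjacent sphere $S$, choose the sign of $t$ so that $U$ lies on the side $t>0$, and identify $S$ isometrically with the unit sphere in $\R^3$. The map $(x,t)\mapsto(1+t)x$ identifies $S\times(-1,1]$ with a punctured ball of radius $2$. Filling in all of these punctures, we obtain a smooth manifold $P\supset U'$ without boundary.

We call $P$ a \emph{piece}, the added points its \emph{centers}, and the parametrized balls of radius $2$ its \emph{caps}. We write $P^\circ=U'$ for the complement of the centers. The open sets $P^\circ$ cover $X$, and two distinct ones are either disjoint or meet in a single open collar. The group $\Gamma$ acts smoothly on the disjoint union of the pieces, and it maps caps to caps by linear isometries. Since the decomposition is locally finite, the stabilizer $\Gamma_P$ acts properly and cocompactly on $P$. So does its finite-index subgroup $\pi_P=\pi\cap\Gamma_P$.

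\subsection{Round metrics on the pieces}\label{sec:round}

\begin{theorem}\label{thm:round}
Assume that $X$ has two ends, or that $X$ has infinitely many ends and $C\neq1$. Then the pieces can be given Riemannian metrics with the following properties.
\begin{enumerate}
\item Each piece is isometric to the unit sphere $S^3$, and $\Gamma$ acts by isometries.
\item The cap at a center $c$ is parametrized by $v\mapsto\exp_c(\delta\lambda v)$, for some $\delta>0$ and some linear isometry $\lambda:\R^3\to T_cP$.
\item If a piece has exactly two centers, then they are antipodal.
\end{enumerate}
\end{theorem}

We need three lemmas.

\begin{lemma}\label{lem:dichotomy}
Each piece is either diffeomorphic to $S^3$ or contractible.
\end{lemma}

\begin{proof}
A piece $P$ is obtained from the closure $\overline U$ by gluing a ball to each boundary sphere. It is simply connected by van Kampen's theorem. Extend the inclusion $\overline U\to P$ to a map $X\to P$ that sends each component of $X\setminus\overline U$ into the corresponding ball. This map is surjective on $H_2$, because $H_2(\overline U)\to H_2(P)$ is. It also sends every sphere of $\cS$ into a ball. Hence $H_2(P)=0$. If $P$ is compact, then it is $S^3$. Otherwise $H_3(P)=0$ as well, and $P$ is contractible.
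\end{proof}

\begin{lemma}\label{lem:preserve}
If $X$ has infinitely many ends, then $C$ preserves each $S\in\cS$ and each side of $S$. In particular, $C$ is finite, preserves each piece, and fixes each center.
\end{lemma}

\begin{proof}
Fix $g\in C$. Since $g$ has bounded displacement, it fixes every end of $X$. Let $A$ be the closure of a side of $S$. Then $A$ and $gA$ contain the same ends, and these form a nonempty proper subset of the ends of $X$. If $gS=S$, it follows that $gA=A$.

Suppose that $gS\neq S$, so these spheres are disjoint. The sets $A$ and $gA$ intersect, and so do their complements. Therefore they are nested. After replacing $g$ by its inverse if necessary, $gA\subset\operatorname{int}A$. The region $Z=A\setminus\operatorname{int}(gA)$ contains no end, so it is compact. The union of the translates $g^kZ$, $k\in\Z$, is open. It is also closed, because $\Gamma$ acts properly. Thus the infinite cyclic group $\langle g\rangle$ acts cocompactly on $X$. Then $X$ has two ends, contrary to assumption.
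\end{proof}

The next lemma adapts the proof of \cite[Thm.\ 4.1]{chen-tshishiku}.

\begin{lemma}\label{lem:compact}
Under the assumptions of Theorem \ref{thm:round}, each piece is diffeomorphic to $S^3$.
\end{lemma}

\begin{proof}
Otherwise some piece $P$ is contractible, by Lemma \ref{lem:dichotomy}. A contractible open 3-manifold has one end. Hence so does $\pi_P$, and in particular $\pi_P$ is not virtually cyclic. If $X$ has two ends, then $\pi$ is virtually cyclic, and we have a contradiction.

In the other case, choose $g\in C$ of prime order $p$, using Lemma \ref{lem:preserve}. A nontrivial periodic diffeomorphism of a connected manifold is nontrivial on every open set, so $g$ acts nontrivially on $P$. By Smith theory \cite[Ch.\ III]{bredon}, its fixed set in $P$ is nonempty and $\Z/p\Z$-acyclic. Since $g$ preserves orientation, the fixed set is a properly embedded 1-manifold. It is therefore a line. The group $\pi_P$ commutes with $g$, so it acts properly on this line. Then $\pi_P$ is virtually cyclic, which is again a contradiction.
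\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:round}]
It suffices to construct a suitable $\Gamma_P$-invariant metric on one piece $P$ from each $\Gamma$-orbit. By Lemma \ref{lem:compact}, $P\cong S^3$ and $\Gamma_P$ is finite. Every smooth action of a finite group on $S^3$ is smoothly conjugate to an orthogonal action \cite{dinkelbach-leeb}. This gives a metric satisfying (1).

Suppose that $P$ has exactly two centers and that they are not antipodal. The midpoint $m$ of the shortest geodesic between them is fixed by $\Gamma_P$. The conformal dilations with poles $\pm m$ commute with $\Gamma_P$, and one of them moves the two centers to antipodal points of the equator. Pulling back the metric by this dilation, we obtain (3).

The caps form a closed $\Gamma_P$-invariant tubular neighborhood of the finite set of centers. So do small metric balls, parametrized by the exponential map. We apply the uniqueness of invariant tubular neighborhoods and equivariant isotopy extension \cite[Ch.\ VI, \S\S2--3]{bredon}. They give a $\Gamma_P$-equivariant diffeomorphism of $P$ that fixes the centers and carries the first parametrization to the second, up to a rescaling and linear isometries. Pulling back the metric once more, we obtain (2), while retaining (1) and (3).
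\end{proof}

\begin{remark}[Counting centers]\label{rmk:centers}
In the situation of Theorem \ref{thm:round}, each piece has at least two centers, since no sphere of $\cS$ has a bounded side. If some piece has three or more centers, then $X$ has at least three ends. Otherwise the dual tree is a line, and $X$ has two ends.
\end{remark}

\section{Constructing circle actions}\label{sec:circle}

In this section we prove the Main Theorem when $X$ has infinitely many ends, and we prove Theorem \ref{thm:pi1}. Both are consequences of the following statement.

\begin{theorem}\label{thm:circle}
Assume that $X$ has infinitely many ends and that $C\neq1$. Then there is an effective smooth circle action on $X$ that has a fixed point, contains $C$, and is normalized by $\Gamma$.
\end{theorem}

\begin{proof}[Proof of the Main Theorem: infinitely many ends]
If $Q_0=1$, take $K=1$. Otherwise there is a nontrivial element $h\in G<C$, by Lemma \ref{lem:lift}. Let $L$ be the circle given by Theorem \ref{thm:circle}. Applying Proposition \ref{prop:descent} to $h$, we find that $L$ commutes with $\Pi$. By averaging, $L$ preserves a $\pi$-invariant metric. Now Lemma \ref{lem:reduction} applies.
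\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pi1}]
We can assume that $f\neq\id$. Take $Q=\langle f\rangle$. Since $f$ is trivial in $\Out(\pi_1(M))$, it has a lift $g$ that commutes with $\pi$. Then $g\in C$, so $g$ belongs to the circle of Theorem \ref{thm:circle}. If a deck transformation reverses this circle, then $g=g^{-1}$, and $f$ has order $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circle}]
Give the pieces the metrics of Theorem \ref{thm:round}. By Lemma \ref{lem:preserve}, the finite group $C$ acts on each piece as a subgroup of $\SO(4)$ that fixes all of the centers. Each of these actions is faithful. We proceed in three steps.

\p{Step 1: $C$ is cyclic}
We argue as in \cite[Thm.\ 4.2]{chen-tshishiku}. By Remark \ref{rmk:centers}, some piece has at least three centers. Three distinct points of $S^3$ span a subspace of $\R^4$ of dimension at least $2$. Hence $C$ is conjugate into $\SO(2)$. Fix a generator $g\in C$.

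\p{Step 2: a circle action on each piece}
On a piece $P$, the element $g$ is a nontrivial orientation-preserving isometry with a fixed point. Its fixed set is therefore a great circle $A_P$, which passes through all of the centers. Let $R_P\cong\SO(2)$ be the group of rotations of $P$ about $A_P$. It contains $g|_P$, and it preserves $P^\circ$. Since $A_P$ is the fixed set of $C$ and $C$ is normal in $\Gamma$, we have
\begin{equation}\label{eqn:natural}
\gamma R_P\gamma^{-1}=R_{\gamma P}\qquad\text{for all }\gamma\in\Gamma.
\end{equation}

On a sphere $S\in\cS$, the element $g$ is a nontrivial rotation. Let $R_S$ be the group of all rotations of $S$ about the same axis. Suppose that $S$ is adjacent to $P$. By Theorem \ref{thm:round}(2), $R_P$ acts on the corresponding cap as the group of linear rotations about the axis of $g$. In other words, it acts on the collar $S\times(-1,1)$ as $R_S\times\id$. This description is the same for the two pieces adjacent to $S$.

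\p{Step 3: gluing}
Let $\xi_P$ be a vector field that generates $R_P$ and whose flow has least period $1$. It is unique up to sign. By Step 2, the fields of adjacent pieces agree up to sign on their common collar. Since the dual graph is a tree, we can choose the signs so that they agree on every collar. The fields $\xi_P|_{P^\circ}$ then define a smooth vector field $\xi$ on $X$. Its flow preserves each $P^\circ$ and is an effective circle action $\rho$. This action fixes $A_P\cap P^\circ$.

Fix $\gamma\in\Gamma$. By (\ref{eqn:natural}), $\gamma_*\xi=\pm\xi$ on each $P^\circ$. The signs agree for adjacent pieces, since $\xi$ does not vanish identically on a collar. Hence $\gamma$ normalizes $\rho$. Similarly, $g=\rho_{\theta_P}$ on $P^\circ$ for some $\theta_P\in\R/\Z$. These angles agree for adjacent pieces, since $\rho$ is effective on each collar. Therefore $g$ belongs to $\rho$.
\end{proof}

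\section{Manifolds with at most two ends}\label{sec:geometric}

In this section we finish the proof of the Main Theorem. We assume that $Q_0\neq1$, and in each case we exhibit a group $L$ as in Lemma \ref{lem:reduction}. The two-ended case again requires Proposition \ref{prop:descent}. The other two cases are standard deductions from known results, which we include for completeness.

\subsection{Two ends}

We first put a product structure on $X$. This is an instance of the geometrization of finite group actions, but here it follows directly from Theorem \ref{thm:round}.

By Remark \ref{rmk:centers}, the dual tree is a line and each piece has two centers. These centers are antipodal, so polar coordinates identify $P^\circ$ with the product of $S^2$ and an open interval. By Theorem \ref{thm:round}(2), the change of coordinates between adjacent pieces is the product of an isometry of $S^2$ and a diffeomorphism of intervals. The elements of $\Gamma$ have the same form in these coordinates. Consequently there is a diffeomorphism $X\cong S^2\times\R$ under which $\Gamma<\Orth(3)\times\Diff(\R)$. The action on $\R$ is proper and cocompact, so it preserves a complete metric. We can therefore assume that
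\[\Gamma<\Orth(3)\times\Isom(\R).\]

Let $L$ be the identity component of the centralizer of $\Pi$ in $\SO(3)\times\R$, where $\R$ acts by translations. The only hypothesis of Lemma \ref{lem:reduction} that needs proof is $G<L$.

Fix $g\in G$. Since $g$ has bounded displacement and preserves orientation, it has the form $(A,t)\in\SO(3)\times\R$. Both $(A,0)$ and $(I,t)$ commute with $\Pi$. If $t\neq0$, then $\Pi$ acts on $\R$ by translations, so $\{I\}\times\R<L$. Thus $(I,t)\in L$ in any case.

Since $L$ is connected and commutes with $\Pi$, its elements preserve each chamber and cover diffeomorphisms of $N$ that are homotopic to the identity. The element $g$ has both of these properties, and hence so does $h=(A,0)$. If $A=I$, we are done. Otherwise, the rotations about the axis of $A$ form a circle action with fixed points. This action is normalized by $\Pi$, because $\Pi$ commutes with $h$. By Proposition \ref{prop:descent} it commutes with $\Pi$, so it lies in $L$. Therefore $h\in L$ and $g\in L$.

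\subsection{One end}

Here $H_2(X)\cong H^1_c(X)=0$, so $N$ is aspherical. Borel's theorem \cite{borel} states that a finite group acting effectively on a closed aspherical manifold with centerless fundamental group injects into the outer automorphism group. Since $Q_0\neq1$, the center of $\pi$ is nontrivial. As $\pi$ is torsion free, $\pi^+$ has an infinite cyclic central subgroup.

By the Seifert fiber space theorem \cite{casson-jungreis,gabai}, the closed orientable irreducible manifold $X/\pi^+$ is Seifert fibered. It is therefore modeled on $\mathbb E^3$, $\Nil$, $\mathbb H^2\times\R$, or $\widetilde{\SL_2(\R)}$ \cite{scott}. By Meeks--Scott \cite{meeks-scott}, a smooth action of a finite group on such a manifold preserves a geometric structure. Applying this to $\Gamma/\pi^+$, we can identify $X$ with the model space so that $\Gamma<\Isom(X)$.

Let $V\lhd\Isom(X)$ be the group of isometries of bounded displacement. For $\mathbb E^3$, it is the group $\R^3$ of translations. For the other three geometries, it is the group $\R$ of translations along the fibers. To see this, recall that every isometry covers an isometry of the base $\mathbb H^2$ or $\mathbb E^2$ \cite[\S4]{scott}. An element of $V$ covers the identity of $\mathbb H^2$, or a translation of $\mathbb E^2$. In the first case it is a translation along the fibers. In the second case it is left multiplication by an element of $\Nil$ with bounded conjugacy class, and such an element is central.

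Thus $V$ is a vector space on which $\Gamma$ acts linearly by conjugation. Let $L$ be the subspace fixed by $\Pi$. It is connected and abelian, it contains $G$, and it is normalized by $\Gamma$. Lemma \ref{lem:reduction} now gives a torus $K$.

\subsection{No ends}

Here $X\cong S^3$, and we can assume that $\Gamma<\Orth(4)$ by \cite{dinkelbach-leeb}.

Suppose first that $\partial M\neq\emptyset$. Each wall is the fixed set of an isometry, so it is a great sphere. Distinct walls are disjoint, so there is exactly one wall $W$, and the preimage of $M$ is a hemisphere. The group $\pi$ acts freely on this hemisphere and fixes its pole. Hence $\pi=1$ and $\Pi=\langle s_W\rangle$. We take $L\cong\SO(3)$ to be the stabilizer of the hemisphere in $\SO(4)$.

If $M$ is closed, we take $L$ to be the centralizer of $\pi$ in $\SO(4)$. We must check that it is connected. If $|\pi|\le2$, then $\pi<\{\pm I\}$ and $L=\SO(4)$. Assume that $|\pi|\ge3$. The centralizer of $\pi$ in $\Orth(4)$ is a product with one factor for each isotypic summand of $\R^4$. This factor is orthogonal, unitary, or symplectic, according as the corresponding irreducible representation has endomorphism algebra $\R$, $\mathbb C$, or $\mathbb H$. It suffices to rule out $\R$.

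The group $\pi$ acts freely on the unit sphere of each irreducible summand. Since $|\pi|\ge3$, such a summand has even dimension. On a summand of dimension $2$, the group acts by rotations, so the endomorphism algebra is $\mathbb C$. In dimension $4$, we use the fact that a finite group acting freely and orthogonally on $S^3$ is conjugate in $\Orth(4)$ into $\mathrm U(2)$ \cite[\S4]{scott}. So the endomorphism algebra again contains $\mathbb C$.

The Main Theorem is now proved in all cases.\qed

\begin{question}
Does the Main Theorem hold for compact 3-orbifolds?
\end{question}

\section{Periodic diffeomorphisms and homeomorphisms}\label{sec:applications}

In this section we deduce the two applications stated in the introduction.

\begin{proof}[Proof of Corollary \ref{cor:periodic}]
Clearly (3) implies (2), and (2) implies (1). Assume (1), with $f\neq\id$. By the Main Theorem, $f$ lies in a compact connected Lie group $K$ that acts smoothly, and hence in a maximal torus $\R^k/\Z^k$ of $K$. Since $f$ has finite order, it is represented by a rational vector. The line through this vector projects to a circle subgroup containing $f$.
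\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homeo}]
Again it suffices to show that (1) implies (3). Let $f$ be a nontrivial periodic homeomorphism that is homotopic to the identity. By Pardon \cite{pardon}, every continuous action of a finite group on a smooth 3-manifold is a uniform limit of smooth actions. Thus $f$ is a uniform limit of periodic diffeomorphisms. Any one of these that is close enough to $f$ is nontrivial and homotopic to $f$. By Corollary \ref{cor:periodic}, it belongs to a smooth circle action.
\end{proof}

\end{document}
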